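# Radii of convergence of integrable connections in arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Poineau and Pulita proved that the radii of convergence of a connection on a Berkovich curve are continuous, piecewise log-linear, and controlled by a locally finite graph. We treat spaces of arbitrary dimension. In residue characteristic $0$, all radii are continuous, piecewise monomial, and factor through a retraction onto a finite complex. In residue characteristic $p$, we prove continuity, piecewise linearity and finiteness theorems for the first radius. We show that in this case the higher radii can be discontinuous already on a surface. The same construction disproves super-harmonicity of the convergence Newton polygon on curves.

## 1. Introduction

Let $K$ be a complete, algebraically closed, non-trivially valued field of characteristic $0$, with residue field $\tilde K$ of characteristic $p\ge0$. "Affinoid" means strictly affinoid, and $\mathbb B$ is the open unit disc.

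Let $X$ be a quasi-smooth affinoid space with an étale map $t:X\to\mathbb A^n$. To measure radii, fix a morphism
$$e:X\times\mathbb B^n\to X,\qquad e(x,0)=x,\qquad t_j\circ e=t_j+\ell_jh_j ,$$
where each $\ell_j$ is either a non-zero constant or $t_j$ (then assumed invertible). Such an $e$ always exists with small constants $\ell_j$, so every quasi-smooth space is locally of this form. Étale charts of smooth or semistable formal models give such maps with $\ell_j\in\{1,t_j\}$. These are the normalisations of [BDV] and, for curves, of [Ba].

Let $E$ be a vector bundle of rank $r$ on $X$ with an integrable connection. For $x\in X$, let $R_i(x)$ be the supremum of the $\rho\le1$ such that $e(x,\cdot)^*E$ has $r-i+1$ independent horizontal sections on $\{|h|<\rho\}$ over $\mathscr H(x)$. Thus $0<R_1\le\dots\le R_r\le1$. The radii are invariant under scalar extension, so the hypotheses on $K$ can always be arranged in characteristic $0$.

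### Known results

*On curves*, $R_1$ is continuous by Baldassarri [Ba]. Pulita [Pu] and Poineau–Pulita [PP1] proved that all $R_i$ are continuous, are piecewise log-linear with slopes of bounded denominator, and factor through a retraction onto a locally finite graph. Kedlaya [K2] removed points of type 4 from this graph, and [PP4] bounds its size.

The paper [PP1, §3.1] leaves open whether the radii are log-linear at points of type 3, and whether the partial heights $R_1\cdots R_i$ are super-harmonic. Super-harmonicity is known outside an exceptional set [PP4], and a link with Liouville numbers is noted in [PP3].

*In higher dimension*, Baldassarri and Di Vizio [BDV] proved that $R_1$ is upper semicontinuous, and continuous at the maximal point of a smooth model. Kedlaya and Xiao [KX] proved piecewise linearity of the radii of a connection on a polyannulus along the skeleton of that polyannulus. The irregularity of formal meromorphic connections is treated in [K3]. I know of no earlier continuity or finiteness theorem on the whole space when $n\ge2$.

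### New results

**Theorem A.** *Let $p=0$. There are an integer $m\geq1$ and a finite affinoid cover of $X$ such that, on each member, every $R_i$ equals $|a_i|^{1/m}$ for an invertible analytic function $a_i$. In particular all $R_i$ are continuous. They factor through a strong deformation retraction of $X$ onto a finite simplicial complex.*

Unlike on curves, $m$ cannot be bounded by the rank. For the solution $\exp(at_1t_2^m)$ on the unit bidisc, with $|a|>1$, one has $R_1(t_1,0)=|at_1|^{-1/m}$ for $|t_1|$ near $1$.

On a polyannulus with coordinates $s_j$, write $\eta_\sigma$ for the Gauss point with $\log|s_j|=\sigma_j$.

**Theorem B.** *Let $p>0$. Fix $c\in|K^\times|$ with $c<1$, and put $R=\min(R_1,c)$.*

1. *$R_1$ is continuous on $X$.*
2. *There is an integer $N$ with the following property. For every complete extension $L/K$, every open polyannulus $A$ over $L$, and every morphism $\gamma:A\to X_L$, the function $\sigma\mapsto\log R(\gamma(\eta_\sigma))$ is concave and piecewise affine, with gradients in $\frac1N\mathbb Z^{\dim A}$.*
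3. *Every interior point of $X$ has an affinoid neighbourhood $V$ containing a **finite** set $\Sigma$ such that*
$$\max_V|a|R^m=\max_\Sigma|a|R^m\qquad(a\in\mathcal O(V),\ m\in\mathbb N).$$
*The values of $R$ on $\Sigma$ determine it on $V$:*
$$R(y)=\inf_{a(y)\neq0,\ m\ge1}\Big(\max_\Sigma|a|R^m\big/|a(y)|\Big)^{1/m}.$$
4. *The pull-back of $R$ to any smooth curve without boundary mapping to $X$ is locally constant outside a locally finite graph.*

The restriction to $R_1$ cannot simply be dropped.

**Theorem C.** *Let $K=\mathbb C_p$. There are integrable connections of rank $3$ with each of the following properties.*

1. *$X$ is the product of an annulus and a disc, and $R_3$ is discontinuous.*
2. *On the same $X$, $\log R_3$ is strictly concave along a segment of the skeleton of an annulus.*
3. *$X$ is a disc, and at some point of type 3 the function $\log R_3$ has a break and $\log(R_1R_2R_3)$ has Laplacian $+1$.*

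Part 3 answers both questions of [PP1] negatively.

For $p>0$, I do not prove that $R_1$ is piecewise monomial as in Theorem A. Nor do I remove the truncation $c<1$ from parts 2–4 of Theorem B.

## 2. Preliminaries

Put $\omega=|p|^{1/(p-1)}$, or $\omega=1$ if $p=0$. Let $\mathcal F_\rho$ be the completion of $L(z)$ for the Gauss norm of radius $\rho$. A differential module $(V,D)$ over $(\mathcal F_\rho,d/dz)$ has *intrinsic radius* $\omega/(\rho|D|_{\rm sp})\le1$. It is *solvable* if this number equals $1$. We use the following results.

**(T1)** [K1, Chs. 9 and 11; DGS, IV.3.1]. Consider a connection on $\mathbb B_L$ with first radius $R_1$ at $0$ and intrinsic radius $e^{-f(\rho)}$ over $\mathcal F_\rho$. Then $f$ is convex in $\log\rho$, and
$$f(\rho)=0\iff\rho\le R_1,\qquad f(\rho)\ge\log(\rho/R_1).$$
The number $\rho e^{-f(\rho)}$ is the minimum of $\rho$ and the first radius at the Gauss point of radius $\rho$. If $G_k$ is the matrix of $D^k$ in a basis, this number equals $\min(\rho,\liminf|G_k/k!|_\rho^{-1/k})$. The Dwork–Robba bound is
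$$|G_k/k!|_\rho\le k^{r-1}(\rho e^{-f(\rho)})^{-k}\max_{j<r}|G_j|_\rho\qquad(k\ge1).$$

**(T2)** [K1, Thm. 10.6.2]. A module over $\mathcal F_\rho$ splits as a direct sum according to the radii of its constituents. Hence, if it has no solvable constituent, $D$ has a bounded inverse. Indeed, the kernel is zero, and the cokernel classifies extensions of the trivial module by $V$, all of which split.

**(T3)** [KX, Thms. 3.3.9 and 3.4.2]. Consider an integrable connection of rank $d$ on a polyannulus. The intrinsic radius of a constituent at $\eta_\sigma$ is the minimum of its intrinsic radii for the coordinate derivations. List these radii, with multiplicity, as $e^{-f_1}\le\dots\le e^{-f_d}$, and put $F_l=f_1+\dots+f_l$. Then $d!F_l$ is locally a maximum of finitely many affine functions with integral gradients. If $F_l$ is affine and $f_l>f_{l+1}$ on an open box, the connection has a direct sum decomposition there separating the first $l$ radii from the others.

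**(T4)** (Elkik; see [Te, Thm. 3.1.3].) A quasi-smooth affinoid space is the intersection of an affine algebraic variety with a closed unit polydisc.

**(T5)** Vector bundles on closed unit polydiscs are free [Lü]. Approximating a basis of a fibre, we see that for $c'<1$ each $x\in X$ has an affinoid neighbourhood $V'$ such that $e^*E$ is free on $V'\times\{|h|\le c'\}$.

### Reduction to families of discs

A *family* is a vector bundle $M$ with integrable connection on $S\times\mathbb B$, with $S$ quasi-smooth affinoid. Write $R_i(s)$ for the radii of the fibre $M_s$ at $0$, and $f(s,\rho)$ for its function from (T1). The Taylor series of the connection in the directions of $S$ gives the following.

**(P)** If $s\in S(L)$ and $\rho<1$, then over a small polydisc around $s$ in $S_L$, the restriction of $M$ to $\{|z|\le\rho\}$ is isomorphic to the pull-back of $M_s$.

Unless stated otherwise, $S=X\times\{|u_1|,\dots,|u_n|\le1\}$ and $M$ is the pull-back of $E$ by $(x,u,z)\mapsto e(x,zu)$. Let $\hat x\in S$ be the Gauss point of the fibre over $x$. The map $x\mapsto\hat x$ is continuous. This use of a generic line goes back to Dwork (see [BDV]).

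**Lemma 1.** $R_i(x)=R_i(\hat x)$ *for all $i$.*

*Proof.* Let $L\supset\mathscr H(x)$ be complete and algebraically closed, and let $H$ be the Gauss completion of $L(u)$. Let $y_1,\dots,y_r$ be a basis of formal horizontal sections of $e(x,\cdot)^*E$. Consider the subspace of those $(c_a)\in H^r$ for which $\sum c_ay_a(zu)$ converges on $|z|<\rho$.

The operator $\nabla_{\partial/\partial u_j}$ preserves convergence and kills each $y_a(zu)$. So the subspace is stable under all $\partial/\partial u_j$. Its reduced echelon basis therefore has entries in the field of constants of $H$, which is $L$. For $c_a\in L$ and $y=\sum c_ay_a$, the series $y(zu)$ converges on $|z|<\rho$ exactly when $y(h)$ converges on $|h|<\rho$. ∎

## 3. Proof of Theorem A

Assume $p=0$. When $\ell_j=t_j$, substitute $\exp(h_j)-1$ for $h_j$. This is an isometry of $\mathbb B$, and afterwards
$$e^*a=\sum_\alpha\partial^\alpha(a)h^\alpha/\alpha!,\qquad\partial_j=\ell_j\,\partial/\partial t_j .$$
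Since $e^*a$ is bounded by $|a|_{\sup}$, the derivation $\partial=\sum u_j\partial_j$ has norm at most $1$ on $\mathcal O(S)$. By compactness, it suffices to construct the cover near a given point $x_0$.

### Step 1. A scalar operator

Choose $v\in E^\vee(X)$ such that $v,\partial v,\dots,\partial^{r-1}v$ is a basis at $\hat x_0$. This is possible because $\partial t_1\neq0$ there: the tuples $(\partial^jv(\hat x_0))_{j<r}$ span all $r$-tuples over $\mathscr H(\hat x_0)$, so the determinant does not vanish on all of them.

Choose $\xi\in(\det E)(X)$ non-zero at $x_0$. Cramer's rule gives $\sum_{j=0}^ra_j\partial^jv=0$, with $a_j\in\mathcal O(X)[u]$ and $a_r=\xi(v\wedge\dots\wedge\partial^{r-1}v)$. Scale so that all $|a_j|\le1$. Choose $\epsilon_0\in|K^\times|$ and an affinoid neighbourhood $U_0$ of $\hat x_0$ on which $|a_r|\ge\epsilon_0$. With $\theta=z\,d/dz$, put
$$P=z^r\sum_j\Big(\sum_k\frac{\partial^ka_j}{k!}z^k\Big)\frac{d^j}{dz^j}=\sum_{k\ge0}z^kq_k(\theta).$$

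For $s\in U_0$, the map $y\mapsto\langle v,y\rangle$ identifies the formal horizontal sections of $M_s$ with the formal solutions of $P$. It preserves convergence on discs of radius less than $1$. Indeed, if $\langle v,y\rangle$ converges then $y$ is meromorphic, and a meromorphic horizontal section has no poles.

The Gauss norm of the polynomial $q_k$ at $s$ is
$$Q_k(s)=\max_j|\partial^{k-r+j}a_j(s)|,$$
where negative orders are omitted. In particular $Q_0\ge\epsilon_0$. We claim that for some $k_0$,
$$Q_k\le\max_{l\le k_0}Q_l\quad\text{on }U_0,\text{ for all }k.\tag{1}$$

We use an ascending chain argument, as in [NY]. Take $\pi\in K$ with $0<|\pi|<\epsilon_0$. The $K^\circ$-algebra $\mathcal O(S)^\circ/\pi$ is finitely generated. Express the $a_j$ and the derivatives of the generators as polynomials in the generators. The generators and the finitely many coefficients that occur generate a noetherian $\partial$-stable subring. Hence finitely many of the $\partial^ka_j$ generate, modulo $\pi$, an ideal containing all of them. This proves (1).

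Call $(s,\rho)\in U_0\times(0,1)$ *regular* if $\max_kQ_k(s)\rho^k$ is attained at a single index $\kappa$. By (1), this is an open condition and $\kappa$ is locally constant. The non-regular values of $\rho$ belong to the finite list
$$(Q_k(s)/Q_l(s))^{1/(l-k)},\qquad k<l\le k_0,\quad Q_k(s),Q_l(s)\ge\epsilon_0.\tag{2}$$

### Step 2. The exponents are constant

*Let $(s,\rho)$ be regular, and let $q$ be $q_\kappa$ divided by a coefficient of maximal absolute value at $s$. Then the reduction $\tilde q$ at $s$ lies in $\tilde K[\theta]$.*

Suppose a coefficient $b$ of $q$ has residue outside $\tilde K$. We may assume $\rho\in|K^\times|$. Take an affinoid neighbourhood of $s$ on which $\rho$ is regular with index $\kappa$. Let $U_1$ be its subdomain where the chosen coefficient is maximal.

If $b$ had a residue $\tilde\beta_j\in\tilde K$ at each Shilov point of $U_1$, then $|\prod(b-\beta_j)|<1$ on $U_1$, which is false at $s$. So we may replace $s$ by a Shilov point of $U_1$.

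Now $\mathscr H(s)$ is finite over the Gauss completion of a field $K(b,b_2,\dots,b_{2n})$. Every finite extension $H$ of $\mathscr H(s)$ is unramified over this completion, since $p=0$ and $|K^\times|$ is divisible. So $\delta=\partial/\partial b$ extends to $H$ with norm $1$. Enlarge $H$ so that $\tilde q$ splits. Since $\tilde b$ is a rational expression in the roots, some root $\tilde\alpha$ satisfies $\tilde\delta\tilde\alpha\ne0$.

We lift $\tilde\alpha$ to an exact exponent by Hill's method. Let $\mathcal R$ be the ring of Laurent series over $H$ converging on $|z|=\rho$. Fix a lift $\alpha_0$ and put $\alpha=\alpha_0+\beta$, with $|\beta|<1$. Up to a monomial factor, the operator $z^{-\alpha}Pz^\alpha$ on $\mathcal R$ is $q(\theta+\alpha)$ plus an operator of norm less than $1$, uniformly in $\beta$.

The entry $q(j+\alpha)$ is a unit of $H^\circ[[\beta]]$ unless $j$ lies in the finite non-empty set $I=\{j\in\mathbb Z:\tilde q(j+\tilde\alpha)=0\}$. Eliminate the coordinates outside $I$ by a Neumann series. The kernel becomes that of an $I\times I$ matrix whose determinant lies in $H^\circ[[\beta]]$ and reduces to $\prod_{j\in I}\tilde q(j+\tilde\alpha+\beta)$. By Weierstrass preparation, the determinant has a zero with $|\beta|<1$. After enlarging $H$, we obtain $\alpha$ with $|\delta\alpha|=1$ and $0\neq\varphi\in\mathcal R$ with $P(z^\alpha\varphi)=0$.

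Let $F=\operatorname{Frac}\mathcal R$. Then $Fz^\alpha$ is a quotient of the differential module $M_s^\vee\otimes F$. For $\lambda\in K$ with $|\lambda|<1$, the map $\tau_\lambda=\exp(\lambda\delta)$ is an isometric $K$-automorphism of $H$. As $\lambda\to0$, the points $\tau_\lambda\circ s\in S(H)$ tend to $s$. By conjugation and (P), $Fz^{\tau_\lambda\alpha}$ is a quotient of $M_s^\vee\otimes F$ for all small $\lambda$.

But $|\tau_\lambda\alpha-\tau_{\lambda'}\alpha|=|\lambda-\lambda'|$, so these exponents are distinct modulo $\mathbb Z$. A module of rank $r$ then has infinitely many non-isomorphic constituents, a contradiction.

### Step 3. Continuity

Let $d(s,\rho)$ be the dimension of the kernel of $P$ on $\mathscr H(s)\langle z/\rho\rangle$. *This function is locally constant on the regular set.*

Fix a regular $(s,\rho)$. By Step 2, lift $\tilde q$ to $q^\flat\in K^\circ[\theta]$. Since $p=0$, there is $j_0$ with $|q^\flat(j)|=1$ for all integers $j\ge j_0$. Take a small connected affinoid neighbourhood $U$ of $s$, and $\rho'$ near $\rho$. Up to a unit of $\mathcal O(U)$, the operator $P$ on $\mathcal A=\mathcal O(U)\langle z/\rho'\rangle$ is $z^\kappa q^\flat(\theta)$ plus an operator of norm less than $\rho'^{\,\kappa}$.

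Its block $z^{j_0}\mathcal A\to z^{j_0+\kappa}\mathcal A$ is therefore invertible, by a Neumann series independent of $\rho'$. Elimination gives a $(j_0+\kappa)\times j_0$ matrix $\Theta$ over $\mathcal O(U)$ with
$$d(s',\rho')=j_0-\operatorname{rank}\Theta(s')\qquad(s'\in U).$$

Suppose all minors of a given size vanish at $s'$. Extend scalars to a field $L$ over which $s'$ becomes rational. By (P), these minors vanish on a polydisc in $U_L$. Since $U_L$ is connected and quasi-smooth, they vanish identically. So the rank is constant, as claimed.

We have $R_i(s)=\sup\{\rho<1:d(s,\rho)\ge r-i+1\}$. Local constancy at regular values arbitrarily close to $R_i(s)$, on either side, shows that $R_i$ is continuous. It also shows that $R_i(s)$ is either $1$ or one of the numbers (2).

### Step 4. Finiteness

**Lemma 2.** *Let $V$ be a reduced equidimensional affinoid space and $a$ a unit with $|a|\le1$. Let $\chi:\{|a|<1\}\to\{0,1\}$ be locally constant. Then $V$ has a finite affinoid cover on each member of which $\chi$ is constant where defined.*

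*Proof.* The zero set $Z$ of $\tilde a$ in the reduction $\tilde V$ is a union of irreducible components. Indeed, over an affine open set avoiding the components contained in $Z$, the maximum principle for $1/a$ gives $|a|=1$.

Let $Z'\subset Z$ be a component, $\eta$ its Shilov point, and $\zeta\in Z'$ a closed point. The formal fibre over $\zeta$ is connected, by Bosch's theorem [Bo].

Its closure contains $\eta$. To see this, take a Laurent neighbourhood $U=\{|g_i|\le1,\ |g'_j|\ge1\}$ with strict inequalities at $\eta$. The reduction of $\mathcal O(U)$ is finite over the ring generated by the reductions of $\mathcal O(V)^\circ$, the $g_i$ and the $1/g'_j$. The last two families vanish at the reduction of $\eta$. So the closure of that point in $\tilde U$ maps onto $Z'$, and $U$ meets the formal fibre.

Thus $\chi=\chi(\eta)$ on all these formal fibres. By density of rigid points, the same holds on the open preimage of $Z'$. Hence $Z$ is a disjoint union of two closed sets over which $\chi=0$ and $\chi=1$ respectively. Cover $\tilde V$ by principal open sets, each missing one of them. ∎

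In (2) we may replace $Q_k$ by $\max(Q_k,\epsilon_0)$. Each $Q_k(\hat x)$ is a maximum of finitely many $|a(x)|$ with $a\in\mathcal O(X)$. So a neighbourhood of $x_0$ has a finite affinoid cover on whose members the candidates for $R_i$, including $1$, have the form $|\text{unit}|^{1/m}$ and are ordered as $\mu_1\le\dots\le\mu_J$.

On $\{\mu_j<\mu_{j+1}\}$, let $\chi_j$ be the indicator function of $R_i\ge\mu_{j+1}$. It is locally constant by Step 3, and
$$R_i=\mu_1\prod_j(\mu_{j+1}/\mu_j)^{\chi_j}.$$
By Lemma 2, we can refine the cover so that all $\chi_j$ are constant. This proves the first assertion of Theorem A.

By (T4), $X$ is semi-algebraic in an affine variety. Refine the cover to a rational one, and approximate its defining functions and the units by algebraic functions. This shows that the $R_i$ are definable in the language of valued fields. By Hrushovski–Loeser [HL, Thms. 11.1.1 and 14.2.1], such a set has a strong deformation retraction onto a finite simplicial complex preserving any finite list of definable functions. ∎

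## 4. The first radius: continuity and piecewise linearity

From now on $p>0$. Fix $c'\in|K^\times|$ with $c<c'<1$.

**Proof of Theorem B(1).** Fix $\rho<1$. We first show that $f(\cdot,\rho)$ is continuous on $S$, working in a local basis given by (T5).

The Leibniz rule gives $\|D^k\|\le b_k(s)$, where
$$b_k(s)=\max_{j\le k}|j!|\,\rho^{-j}|G_{k-j}|_{s,\rho}.$$
Since $|j!|^{1/j}\to\omega$ and $|G_j|\le\|D^j\|$, we get $|D|_{\rm sp}=\inf_kb_k^{1/k}$. The $b_k$ are continuous, so $f(\cdot,\rho)$ is upper semicontinuous.

As in [BDV], (T1) gives, for a locally uniform constant $C$,
$$e^{f(s,\rho)}/\rho=\max\Big(\rho^{-1},\ \sup_{k\ge1}\big(|G_k/k!|_{s,\rho}/Ck^{r-1}\big)^{1/k}\Big).$$
So $f(\cdot,\rho)$ is also lower semicontinuous.

It follows that $\{R_1<\rho\}=\{f(\cdot,\rho)>0\}$ is open. If $\rho<R_1(s)$, then $R_1(s')\ge\rho e^{-f(s',\rho)}$, and the right side tends to $\rho$ as $s'\to s$. Thus $R_1$ is continuous on $S$. Lemma 1 concludes. ∎

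The difficulty in part 2 is that $R_1(s)$ involves only the derivation $d/dz$, whereas (T3) involves all derivations at once. We get around this by comparing $M$ with its restriction to $z=0$. A similar device appears in the ramification theory of Abbes and Saito [AS].

**Proposition 3.** *Let $M$ be any family over any quasi-smooth affinoid $S$. There is $N$ such that, for every open polyannulus $A$ over $L$ and every $\gamma:A\to S_L$, the function*
$$\psi(\sigma)=\log\min(R_1(\gamma(\eta_\sigma)),c)$$
*is concave and piecewise affine, with gradients in $\frac1N\mathbb Z^{\dim A}$.*

*Proof.* Pull $M$ back to $A\times\mathbb B$. Let $M_0$ be the pull-back of $M|_{z=0}$ under the projection to $A$, and put $W=\mathcal Hom(M_0,M)$.

Parallel transport from $z=0$ is an invertible formal section $Y$ of $W$. It is horizontal in all directions: its covariant derivatives along $A$ are $z$-horizontal and vanish at $z=0$.

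Over the product of a closed sub-polyannulus with $\{|z|\le c'\}$, embed $W$ as a summand of a free module and write $Y=\sum Y_kz^k$. Then
$$\psi(\sigma)=\min\big(\log c,\ \liminf_k-\tfrac1k\log|Y_k|_{\eta_\sigma}\big).$$
So $\psi$ is concave, hence continuous. With $\tau=\log|z|$, the section $Y$ is analytic on $\{\tau<\psi(\sigma)\}$, since convergence on a box can be tested at its vertices.

*Bounding the slopes.* Let $f_l,F_l$ be the functions of $(\sigma,\tau)$ attached to $W$ by (T3). Cover $S\times\{|z|\le c'\}$ by finitely many affinoids on which $M$ is free, with connection matrix a finite sum $\sum G_a\,dg_a$. The derivations $s_j\partial/\partial s_j$ and $z\partial/\partial z$ have norm at most $1$ at Gauss points. So their matrices on $M$ and $M_0$ are bounded independently of $A$ and $\gamma$.

Thus $0\le F_l\le C$ for $\tau\le\log c'$, with $C$ independent of $A$ and $\gamma$. Convexity gives
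$$0\le\partial F_l/\partial\tau\le C/\log(c'/c)\qquad(\tau<\log c).$$
By (T3), in this region all $F_l$ are locally affine outside a locally finite union of hyperplanes $a\cdot\sigma+b\tau=\text{const}$. Here $(a,b)$ is a non-zero integer vector and $|b|\le b_0:=\lceil(r^2)!\,C/\log(c'/c)\rceil$.

*Where $\psi<\log c$, the graph of $\psi$ lies in these hyperplanes.* Suppose not. Take an open box around a point of the graph on which all $f_l$ are affine. Each $f_l$ is then identically zero or everywhere positive on the box. By (T3), $W=W^0\oplus W^+$ there, where all intrinsic radii of $W^0$ equal $1$ and none of those of $W^+$ does.

Below the graph, the horizontal section $Y$ lies in $W^0$. So the evaluation map $W^0\otimes M_0\to M$ is surjective there. Its cokernel carries a connection and is therefore locally free. Hence the map is surjective over the whole box.

Both $W^0$ and $M_0$ are solvable for $d/dz$, so $M$ is solvable for $d/dz$ at every Gauss point of the box. Above the graph, this contradicts (T1).

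Thus, off a locally finite union of hyperplanes in $\sigma$-space, $\psi$ takes its values among a locally finite list of affine functions with gradients $0$ or $-a/b$. Being continuous and concave, it is piecewise affine. Take $N=b_0!$. ∎

To obtain **Theorem B(2)**, extend $L$ to the Gauss completion of $L(u)$, and apply Proposition 3 and Lemma 1 to the map $(\gamma,u)$.

## 5. The first radius: finiteness

We approximate $R$ by functions defined by finitely many analytic inequalities. We then bound the number of their Shilov points uniformly. This is a higher-dimensional form of the mass count in [PP2].

### 5.1. An exact criterion for the spectral norm

Let $Z$ be affinoid, let $G$ be an $r\times r$ matrix over $\mathcal O(Z)\langle z\rangle$, and put $D=d/dz+G$. For $q$ a power of $p$, let $A_q$ be the $\mathcal O(Z)\langle z^q\rangle$-linear operator that agrees with $D$ on the vectors $z^a\mathbf e_b$, for $0\le a<q$ and $1\le b\le r$. Write
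$$\det(T-A_q)=\sum_j\chi_jT^{rq-j}.$$
At $\zeta\in Z$, both operators act on $\mathcal F_1^{\,r}$ over $\mathscr H(\zeta)$. The Leibniz rule gives $\|D-A_q\|\le|q|$, also after any scalar extension.

**Lemma 4.** *Let $\lambda>\omega$. If $q$ is large enough, then at every $\zeta\in Z$,*
$$|D|_{\rm sp}\le\lambda\iff|\chi_j|\le\lambda^j\ \text{ for all }j.$$

*Proof.* Let $Z'\subset Z\times\mathbb A^1$ be the compact set of points $(\zeta,T)$ where $T$ is the Gauss point of some radius $\mu\in[\lambda,2\lambda]$ over $\mathscr H(\zeta)$.

*At each point of $Z'$, the operator $T-D$ has a bounded inverse.* By (T2), it suffices to exclude a solvable constituent of $D-T$. Suppose there is one, and adjoin independent Gauss variables $T_0,\dots,T_r$ of radius $\mu$. For each $i$, some constituent of $D$ becomes solvable after twisting by $-T_i$. These $r+1$ constituents are pairwise non-isomorphic, because $d/dz+T_i-T_j$ has spectral norm $\mu>\omega$. This is impossible in rank $r$.

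*The inverses are uniformly bounded on $Z'$.* Let $C_0$ be the norm of the inverse at one point, and choose $q_0$ with $2C_0|q_0|<1$. Then $(T-A_{q_0})^{-1}$ exists there and has norm $C_0$. By Cramer's rule, it has norm at most $2C_0$ nearby. So the same bound holds nearby for $(T-D)^{-1}$. Compactness gives a uniform bound $C$.

Choose $q$ with $C|q|<1$. Then $(T-A_q)^{-1}$ is also bounded by $C$ on $Z'$. Let $P$ be one of $D$ and $A_q$, and let $P'$ be the other. Suppose $|P|_{\rm sp}\le\lambda$ at $\zeta$. For $\mu>\lambda$ we have $(T-P)^{-1}=\sum_kT^{-k-1}P^k$. The powers of $T$ are orthogonal, so $\|P^k\|\le C\mu^{k+1}$. Letting $\mu\to\lambda$ gives $\|P^k\|\le C\lambda^{k+1}$.

Expand $P'^k=(P+(P'-P))^k$. A word with $j$ factors $P'-P$ has norm at most $C\lambda^{k+1}(C|q|)^j$. Hence $|P'|_{\rm sp}\le\lambda$.

So $|D|_{\rm sp}\le\lambda$ if and only if $|A_q|_{\rm sp}\le\lambda$. Since $A_q$ is linear, this is the stated condition on its characteristic polynomial. ∎

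### 5.2. The approximants

For $\varepsilon>0$ in $\log|K^\times|$, put
$$R^\varepsilon(x)=\max\{\rho\le c:f(\hat x,\rho)\le\varepsilon\}.$$
By (T1),
$$R\le R^\varepsilon\le e^\varepsilon R.\tag{3}$$

**Proposition 5.**

(a) *Let $V'$ be as in (T5). For each $\varepsilon$ there are an integer $\kappa\ge1$ and finitely many $a_j\in\mathcal O(V')$ with $(R^\varepsilon)^{-\kappa}=\max_j|a_j|$ on $V'$. One of them is a constant of absolute value $c^{-\kappa}$.*

(b) *There is $N'$, independent of $\varepsilon$, such that the slopes of $\log R^\varepsilon$ along the skeleton of any annulus mapping to any $X_L$ lie in $\frac1{N'}\mathbb Z$.*

*Proof.* (a) Let $G(x,u,z)$ be the matrix of $\nabla_{d/dz}$ on $M$. Apply Lemma 4 to the matrix $wG(x,u,wz)$ on $Z=V'\times\{|u|\le1\}\times\{|w|\le c\}$, with $\lambda=\omega e^\varepsilon$. At the Gauss point $|w|=\rho$ over $\hat x$, the spectral norm is $\omega e^{f(\hat x,\rho)}$.

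Expand the $\chi_j$ in $u,w,z$. The condition $f(\hat x,\rho)\le\varepsilon$ becomes a family of inequalities $|a(x)|\rho^k\le\lambda^j$ with $a\in\mathcal O(V')$. All but finitely many hold for all $x$ and all $\rho\le c$. Those with $k=0$ always hold, since $f(\hat x,\rho)=0$ for small $\rho$. Scaling the remaining $a$ and raising them to suitable powers gives (a).

(b) Apply Proposition 3 to the pull-back of $M$ by $(s,w,z)\mapsto(s,w+z)$, a family over $S\times\{|w|\le c\}$. Use the product of the given annulus with an annulus in $w$, with $u$ generic as before. By (T1),
$$f\big(\widehat{\gamma(\eta_\sigma)},e^\tau\big)=\max(0,\tau-\psi(\sigma,\tau))\qquad(\tau<\log c).$$
This function is piecewise affine, with gradients $(a,b)/N$ where $a,b\in\mathbb Z$ and $N$ is uniform.

Where it is positive, $b\ge1$, because it is convex in $\tau$ and vanishes for small $\tau$. Moreover $b$ is uniformly bounded, by convexity and the boundedness of $f(\cdot,c')$ on $S$. The slopes $-a/b$ of the level curve $f=\varepsilon$ therefore have uniformly bounded denominators. ∎

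**Proof of Theorem B(4).** We use potential theory on curves [Th]. By Proposition 5, the pull-back of $-\log R^\varepsilon$ is subharmonic, and its Laplacian is a sum of point masses in $\frac1{N'}\mathbb N$. By (3), these measures converge vaguely to the Laplacian of $-\log R$. They have locally bounded mass, so the limit has locally finite support.

Choose a locally finite graph containing this support whose complement is a union of open discs. On each disc $\log R$ is harmonic, hence constant. ∎

### 5.3. Two lemmas on valuations

Divisorial valuations are normalised to have value group $\mathbb Z$.

**Lemma 6.** *Let $\Delta$ be a $\mathbb Q$-Cartier $\mathbb Q$-divisor on a normal projective variety $Y$ of dimension $n$ over $\tilde K$. If $v(\Delta)\in\mathbb Z$ for every divisorial valuation $v$, then $\Delta^n\in\mathbb Z$.*

*Proof.* We use induction on $n$, the case $n=1$ being clear. Write $\Delta=\sum m_ZZ$ with $m_Z\in\mathbb Z$. It suffices to show that each $\Delta^{n-1}\cdot Z$ is an integer. Adding a principal divisor, assume $m_Z=0$. By induction, applied to the normalisation of $Z$, it suffices to show that $w(\Delta|_Z)\in\mathbb Z$ for every divisorial valuation $w$ of $\tilde K(Z)$.

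After a normalised blow-up that is an isomorphism at the generic point of $Z$, the centre of $w$ has codimension $2$ in $Y$. Resolve the two-dimensional excellent local ring at that centre [Li], and make the strict transform of $Z$ regular. The pull-back of $\Delta$ has integer coefficients on a regular scheme, so it is Cartier. Its restriction to the strict transform therefore has integral order at $w$. ∎

**Lemma 7.** *Let $\mathcal X$ be an integral $K$-variety of dimension $n$. Let $\eta\in\mathcal X^{\rm an}$ be a point whose residue field $\mathsf k=\widetilde{\mathscr H(\eta)}$ has transcendence degree $n$, and let $v$ be a divisorial valuation of $\mathsf k$. Over some complete extension $L$, there are a smooth curve mapping to $\mathcal X_L$, a point $\eta'$ above $\eta$, and an annular branch at $\eta'$ with the following property. If $a\in K(\mathcal X)$ and $|a(\eta)|=1$, then $\log|a|$ has outgoing slope $-v(\tilde a)$ on that branch.*

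*Proof.* Since $\tilde K$ is perfect, there is an affine model $Y_0$ of $\mathsf k$ with an étale map $(\tilde x_1,\dots,\tilde x_n):Y_0\to\mathbb A^n$ such that $v$ is the order along the prime divisor $\tilde x_1=0$. Lift the $\tilde x_j$ to $x_j\in K(\mathcal X)$. The Gauss completion of $K(x_1,\dots,x_n)$ is stable [BGR, 5.3.2]. So $\mathscr H(\eta)$ is a finite unramified extension of it.

Let $L$ be a completed algebraic closure of the Gauss completion of $K(x_2,\dots,x_n)$. Shrink $\mathcal X$ so that $(x_1,\dots,x_n)$ is étale, and take the base change to $L$ of the generic fibre of $(x_2,\dots,x_n)$.

By unramifiedness, the points of this curve lying over $\eta$ and over the Gauss point of the $x_1$-line correspond to the components of $Y_0\times_{\mathbb A^{n-1}}\operatorname{Spec}\tilde L$. Their residue fields are the function fields of those components.

Choose a component and a zero of $\tilde x_1$ on it. By étaleness, $\tilde x_1$ is a uniformiser there, so the order of vanishing restricts to $v$ on $\mathsf k$. The corresponding branch has the required property, by the usual slope formula. ∎

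### 5.4. Proof of Theorem B(3)

Let $x$ be an interior point of $X$, and take $V'$ as in (T5). By (T4), $V'$ is the intersection of a unit polydisc with a variety $\mathcal X$ of pure dimension $n$, with coordinates $y_i$. Since $x$ is interior, the residues of the $y_i(x)$ lie in $\tilde K$. After translating and rescaling, we may assume
$$V'=\mathcal X^{\rm an}\cap\{|y|\le\beta^2\},\qquad\beta>1,\qquad|y(x)|<1 .$$
Put $V=V'\cap\{|y|\le1\}$ and $V''=V'\cap\{|y|\le\beta\}$.

Fix $\varepsilon$, and take $\kappa$ and the $a_j$ from Proposition 5(a). The $a_j$ lift to power series on $\{|y|\le\beta^2\}$ of norm at most $C_1(\min_XR)^{-\kappa}$, with $C_1$ independent of $\varepsilon$. So there is $d_0$, independent of $\varepsilon$, such that truncating them in degree $\kappa d_0$ causes an error less than $1$ on $V''$. This does not change $\max|a_j|$ on $V''$. We may therefore assume that the $a_j$ are polynomials of degree at most $\kappa d_0$.

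Let $V_j\subset V$ be the rational domain where $|a_j|$ is maximal. Let $\Sigma_\varepsilon$ be the union of the Shilov boundaries of the $V_j$. On $V_j$ we have $(|a|(R^\varepsilon)^m)^\kappa=|a^\kappa/a_j^m|$. Hence
$$\max_V|a|(R^\varepsilon)^m=\max_{\Sigma_\varepsilon}|a|(R^\varepsilon)^m.\tag{4}$$

**Claim.** With $d=d_0+1$, we have $\#\Sigma_\varepsilon\le(N'd)^n\deg\mathcal X$.

List the polynomials $a_j$ and $a_jy_i^\kappa$ as $P_0,\dots,P_J$. They have degree at most $\kappa d$, and on $V''$
$$\log\max_l|P_l|=\kappa\big(-\log R^\varepsilon+\log\max(1,|y|)\big).\tag{5}$$

Let $\eta\in\Sigma_\varepsilon$ be a Shilov point of $V_j$. Then $|\mathscr H(\eta)^\times|=|K^\times|$, and the residue field $\mathsf k_\eta$ has transcendence degree $n$. It is finite over the field generated by the residues of the $y_i$ and the $a_l/a_j$. Choose $b\in K$ with $|b|=\max_l|P_l(\eta)|$, and let $\tilde P_l\in\mathsf k_\eta$ be the residue of $P_l/b$. The closure $Z_\eta$ of $(\tilde P_0:\dots:\tilde P_J)$ in $\mathbb P^J_{\tilde K}$ then has dimension $n$.

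Choose $K^\circ$-linear combinations $Q_0,\dots,Q_n$ of the $P_l$ whose reduced linear forms have no common zero on any $Z_\eta$. Each $\eta$ then induces the Gauss norm on $K(Q_1/Q_0,\dots,Q_n/Q_0)$. Let $\delta_\eta$ be the corresponding residue degree. The fundamental inequality for extensions of valuations and Bézout's theorem, applied to each component of $\mathcal X$, give
$$\sum_{\eta\in\Sigma_\varepsilon}\delta_\eta\le(\kappa d)^n\deg\mathcal X.\tag{6}$$

Let $Y$ be a normal projective model of $\mathsf k_\eta$ mapping to $Z_\eta$. Let $H$ be the Cartier divisor for which $\mathcal O_Y(H)$ is generated by the $\tilde P_l$. Then $H^n=\delta_\eta$, and $v(H)=-\min_lv(\tilde P_l)$ for every divisorial valuation $v$.

By Lemma 7, $v(H)$ is the slope of (5) along an annulus mapping into $V''$. By Proposition 5(b), it lies in $\frac\kappa{N'}\mathbb Z$. Lemma 6, applied to $\frac{N'}\kappa H$, shows that $(N'/\kappa)^n\delta_\eta$ is a positive integer. Thus $\delta_\eta\ge(\kappa/N')^n$. With (6), this proves the claim.

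View the $\Sigma_\varepsilon$ as tuples of a fixed length in the compact space $V$. Let $\Sigma$ be a cluster point as $\varepsilon\to0$. By (3), (4) and the continuity of $R$, we get $\max_V|a|R^m=\max_\Sigma|a|R^m$.

This identity shows that $R(y)$ is at most the infimum in the statement. Conversely, take $m=\kappa$ and $a=a_j$, with $|a_j(y)|$ maximal. Since $|a_j|R^\kappa\le1$ on $V$, the infimum is at most $R^\varepsilon(y)$. Let $\varepsilon\to0$. ∎

## 6. Proof of Theorem C

Let $H_n\in\mathbb Z[z]$ be the monic Hermite polynomials, so that $H_n''-zH_n'+nH_n=0$. For $\rho\ge1$ they form an orthogonal basis of $L\langle z/\rho\rangle$, with $|H_n|=\rho^n$. The operator
$$\mathcal L=\partial_z^2-z\partial_z+a$$
is diagonal in this basis: $\mathcal LH_n=(a-n)H_n$.

Choose strictly increasing sequences of positive integers $n_j$ and $k_j$ with
$$n_{j+1}\equiv n_j,\qquad k_{j+1}\equiv k_j\pmod{p^{\,j(n_j+k_j)}}.$$
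The ratios $k_j/n_j$ can be made as close as we wish to any prescribed positive numbers. Let $a,b\in\mathbb Z_p$ be the limits of $n_j$ and $k_j$. Then $a\notin\mathbb N$, since otherwise the congruences would force $n_j=a$ for large $j$.

Choose $c_j\in p^{\mathbb Z}$ with $\log|c_j|=O(n_j)$. The series
$$g_1=\sum_j(a-n_j)c_js^{k_j}H_{n_j}(z),\qquad g_2=\sum_j(k_j-b)c_js^{k_j}H_{n_j}(z)$$
are entire, and $(s\partial_s-b)g_1=\mathcal Lg_2$. This identity is the integrability condition for the system
$$\mathcal Ly=g_1w,\qquad(s\partial_s-b)y=g_2w,\qquad dw=0$$
in the unknowns $(y,\partial_zy,w)$.

We obtain an integrable connection of rank $3$ on
$$X=\{\Lambda^{-1}\le|s|\le\Lambda,\ |z|\le\Lambda\},$$
where $\Lambda=|\lambda|>3$ for some $\lambda\in K$. Take $t=(s,z)$ and $\ell=(s,\lambda)$. Let $x_\sigma$ be the Gauss point $\log|s|=\sigma$ on the annulus $z=0$, and define
$$\log\varrho(\sigma)=\liminf_j\frac{-\log|c_j|-k_j\sigma}{n_j}.$$

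Since $a\notin\mathbb N$, on a disc $\{s=s_0,\ |z|\le\rho\}$ with $\rho\ge1$ the only possible solutions are
$$y=w\sum_jc_js_0^{k_j}H_{n_j}(z).$$
Conversely, if $\varrho(\sigma)>1$, the series $\sum c_js^{k_j}H_{n_j}$ converges for $\log|s|=\sigma$ and $|z|<\varrho(\sigma)$. It solves the full system there with $w=1$. Therefore
$$\Lambda R_3(x_\sigma)=\min(\varrho(\sigma),\Lambda)\ \text{ if }\varrho(\sigma)>1,\qquad\Lambda R_3(x_\sigma)\le1\ \text{ otherwise.}$$

**Part 1.** Take $c_j=1$ and $k_j/n_j\to\infty$. Then $R_3(x_\sigma)=1$ for $\sigma<0$, and $R_3(x_\sigma)\le\Lambda^{-1}$ for $\sigma\ge0$.

**Part 2.** Let the set of cluster values of $\nu_j=k_j/n_j$ be $[0,1]$, and take $-\log|c_j|=n_j(1+\nu_j^2/2)+O(1)$. For $0\le\sigma\le1$,
$$\log(\Lambda R_3(x_\sigma))=\min_{0\le\nu\le1}(1+\nu^2/2-\nu\sigma)=1-\sigma^2/2 .$$

**Part 3.** Restrict to the disc $s=1$. Choose $\rho_1\in(1,\Lambda)\setminus p^{\mathbb Q}$, and take $-\log|c_j|/n_j\to\log\rho_1$. We compute the radii at the Gauss point of radius $\rho\in(1,\Lambda)$, measured in the coordinate $z$.

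The submodule $w=0$ is defined by $\mathcal L$. By the Christol–Dwork theorem [K1, Thm. 6.5.3], its spectral norm is $\rho$. So it has a constituent of radius $\omega/\rho$. Since $|a-n_j|\to0$, the connection is not bounded below on the vectors $(H_{n_j},H_{n_j}')$. By (T2), the other constituent is solvable. The quotient by this submodule is trivial.

The three radii, truncated at $\rho$, are thus $\omega/\rho$, $\rho$ and $\rho$ [K1, Thm. 11.9.2]. A radius exceeding $\rho$ comes from a solution on a larger disc centred at $0$. Up to a scalar, the only candidate is $\sum c_jH_{n_j}$, whose radius is $\rho_1$. Hence
$$\Lambda\cdot(R_1,R_2,R_3)=\big(\omega/\rho,\ \rho,\ \max(\rho,\rho_1)\big).$$
The Gauss point of radius $\rho_1$ has type 3. Along its two branches, both $\log R_3$ and $\log(R_1R_2R_3)$ have outgoing slopes $0$ and $1$. ∎
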